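\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RE}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Global Solutions of the Hydrostatic Euler Equations]{Global Solutions of the Hydrostatic Euler Equations near Shear Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{global existence, inviscid damping, hydrostatic approximation, Riemann--Hilbert problem}
\subjclass[2020]{Primary 35Q31; Secondary 35A01, 35B40, 35Q15, 76E05}

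\begin{abstract}
We show that every small analytic perturbation of a stable monotone shear flow in a channel generates a global analytic solution of the hydrostatic Euler equations. No condition is imposed on the vorticity at the walls. Periodic solutions converge to a shear flow, which is computed explicitly from the initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Long waves of an ideal fluid in the channel $\RE\times[0,1]$ are governed by the hydrostatic Euler equations
\begin{gather}
u_t+uu_x+vu_y=-p_x,\qquad u_x+v_y=0,\label{e:HE}\\
v(t,x,0)=v(t,x,1)=0,\qquad u(0,x,y)=u_0(x,y),\label{e:data}
\end{gather}
where the pressure $p=p(t,x)$ does not depend on $y$. The flux through the channel is a function of $t$ alone, and we fix the frame of reference by requiring
\begin{equation}\label{e:flux}
\int_0^1u\,dy=0.
\end{equation}

Solutions exist for a short time if the data are analytic \cite{KTVZ} or strictly convex in $y$ \cite{Bre,MW}. In general the problem is ill-posed in Sobolev spaces \cite{Ren,HN}.

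What is known about longer times points to breakdown. Cao, Ibrahim, Nakanishi and Titi \cite{CINT} and Wong \cite{Won} found smooth solutions that blow up, and such singularities are described in \cite{CIL,CIQ}. Ca\~nulef-Aguilar \cite{Can} gave conditions under which a convex solution must either become singular or lose its convexity. Wong \cite{Won} pointed out the lack of any global existence theorem. Such a theorem is now available for small analytic data if vertical viscosity is added \cite{PZZ}. For the inviscid system, as far as we know, global smooth solutions have not been obtained for any open set of data.

We prove global existence for all small analytic perturbations of a stable monotone shear flow, for instance Couette flow; see theorem \ref{t:main}. The perturbation need not decay or be periodic in $x$. If it is periodic, the solution converges to a shear flow, at nearly the rates $t^{-1}$ for $u$ and $t^{-2}$ for $v$ of the linear theory, and we give a formula for the limit. Smallness in $C^\infty$ is not enough for this conclusion; see proposition \ref{p:sharp}.

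For the full Euler equations, convergence of this kind is known as nonlinear inviscid damping. It was proved by Bedrossian and Masmoudi \cite{BM} without walls, and in \cite{IJ,MZ} for vorticity perturbations supported away from the walls; see \cite{HIZ} for perturbations of Couette flow supported up to the boundary. In our case the vertical velocity loses a derivative, and the vorticity may vary along both walls.

Our proof uses integrability in place of energy estimates. The conservation laws, the kinetic formulation and the role of the Cauchy transform of the velocity profile go back to Benney \cite{Ben}, Zakharov \cite{Zak} and Gibbons \cite{Gib}. Nonlinear Riemann--Hilbert problems with area-preserving data were used for dispersionless equations by Takasaki and Takebe \cite{TT} and by Manakov and Santini \cite{MS}. Our continuation argument is in the spirit of the holomorphic disks of LeBrun and Mason \cite{LM} and of automatic transversality \cite{HLS}. The new ingredients are a Riemann--Hilbert problem that encodes \eqref{e:HE}--\eqref{e:flux}, walls included, and a count of zeros (proposition \ref{p:twist}) that controls its solutions for all time.

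Section \ref{s:main} reduces the theorem to three lemmas, which are proved in sections \ref{s:col}--\ref{s:tech}. Section \ref{s:sharp} concerns non-analytic data.

\section{Main Theorem and Its Proof}\label{s:main}

For a continuous real function $\phi$ on $[0,1]$, let
\[G_\phi(q):=\int_0^1\frac{dy}{q-\phi(y)},\]
and let $K_\phi(\lambda)=\lambda^{-1}+\int_0^1\phi\,dy+O(\lambda)$ be the inverse of $G_\phi$ near $q=\infty$. An increasing $\phi$ is determined by $K_\phi$.

\begin{defn}
A real analytic function $U$ on $[0,1]$ with $U'>0$ and $\int_0^1U\,dy=0$ is \emph{stable} if
\begin{equation}\label{e:stable}
\inf_{q\in\CC\setminus[U(0),U(1)]}\Big|(q-U(0))(q-U(1))\int_0^1\frac{dy}{(q-U(y))^2}\Big|>0.
\end{equation}
\end{defn}

The integral is the dispersion function of the linearized equations, so \eqref{e:stable} excludes unstable and embedded wave speeds. For Couette flow $U=y-\frac12$, the expression in \eqref{e:stable} is identically $1$. The condition also holds whenever $U''>0$. Indeed, let $[a,b]$ be the range of $U$. The derivative of $(U^{-1})'\mathbf 1_{[a,b]}$ is a point mass at $a$ minus a positive measure $\varpi$, which has an atom at $b$ and a positive density on $(a,b)$. The expression equals $(q-b)\int\frac{s-a}{q-s}\,d\varpi(s)$, which has no zeros and no vanishing boundary values. The case $U''<0$ is symmetric.

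\begin{thm}[Global Existence and Damping]\label{t:main}
Let $U$ be stable and holomorphic in a complex neighborhood $\mathcal N$ of $[0,1]$. There are $\eps_0,C>0$, depending only on $U$ and $\mathcal N$, with the following property. Let $u_0:\RE\times[0,1]\to\RE$ satisfy \eqref{e:flux}. Suppose that, for some $\sigma\in(0,1]$ and $\eps\in(0,\eps_0]$, it has a holomorphic extension with
\[|u_0(x,y)-U(y)|\le\eps\qquad\text{for }|\Im x|<\sigma,\ y\in\mathcal N.\]
\begin{itemize}
\item[(i)] Problem \eqref{e:HE}--\eqref{e:flux} has a real analytic solution for all $t\in\RE$, and $(u,v,p_x)$ is unique in this class.
\item[(ii)] If $u_0$ is periodic in $x$, there are an increasing function $U_\infty(y)$ and a constant $C_0$ such that for all $t\in\RE$,
\begin{align*}
\|u(t)-U_\infty\|_{L^\infty}+\|u_x(t)\|_{L^\infty}&\le C_0(1+|t|)^{-1+C\eps},\\
\|v(t)\|_{L^\infty}+\|p_x(t)\|_{L^\infty}&\le C_0(1+|t|)^{-2+C\eps}.
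\end{align*}
\item[(iii)] In that case, with $\av{\cdot}$ denoting the mean in $x$, the limit is given by
\begin{equation}\label{e:limit}
K_{U_\infty}(\lambda)=\av{K_{u_0(x,\cdot)}(\lambda)}\qquad\text{for }\lambda\text{ near }0.
\end{equation}
\end{itemize}
\end{thm}

Note that $\eps_0$ does not depend on $\sigma$. The function $K_\phi(\lambda)-1/\lambda$ is Voiculescu's $R$-transform \cite{Voi} of the distribution of $\phi$. Thus \eqref{e:limit} says that the final profile is the average of the initial profiles in the sense of free convolution.

Below, $C$ and the constants in $O(\eps)$ depend only on $U$ and $\mathcal N$, while $C_0$ may also depend on $u_0,\sigma,\eps$. We decrease $\eps_0$ finitely many times. In the periodic case we rescale $(t,x)$ so that the period is $1$; this affects only $\sigma$.

\begin{proof}
The plan is to find, for each $(t,x)$, the initial position $\xi$ and the initial horizontal velocity $\eta$ of the particle that passes $x$ at time $t$ with horizontal velocity $q$.

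\medskip\noindent\underline{Step 1:} (Transform the Initial Data)\medskip

For an interval $I=[a,b]$ with midpoint $m$ and half-length $\ell$, the substitution
\begin{equation}\label{e:rho}
\rho=\log\frac{q-a}{q-b},\qquad q=m+\ell\coth\frac\rho2
\end{equation}
maps $\widehat\CC\setminus I$ conformally onto the strip $|\Im\rho|<\pi$, and sends $\infty$ to $0$.

Let $a_0(x),b_0(x),m_0(x),\ell_0(x)$ be these quantities for the range of $u_0(x,\cdot)$. Let $f_0(x,\cdot)$ be the derivative of the inverse function of $u_0(x,\cdot)$, and let $g(x,s):=f_0(x,m_0+\ell_0s)$. In the variable $\rho$, the function $G_{u_0(x,\cdot)}$ becomes
\begin{equation}\label{e:Lambda}
\Lambda(x,\rho):=\int_{-1}^1\frac{g(x,s')}{s-s'}\,ds'=g(x,s)\rho+\int_{-1}^1\frac{g(x,s')-g(x,s)}{s-s'}\,ds',
\end{equation}
where $s=\coth(\rho/2)$. The last integral is holomorphic for $s$ near $[-1,1]$. Hence \eqref{e:Lambda} defines $\Lambda$ for $|\Im x|<\sigma$ and for $\rho$ in a slightly wider strip. A subscript $U$ marks the same objects built from $U$.

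\begin{lem}\label{l:data}
There are $\delta\in(0,\frac14)$, depending only on $U$ and $\mathcal N$, and a holomorphic function $R$ on
\[\DD:=\{(x,z):|\Im z|<\pi+\delta,\ |\Im x|<2r(z)\},\qquad r(z):=\frac{\sigma}{10(1+|z|)},\]
real for real arguments, with $\Lambda(x,R(x,z))=\Lambda_U(z)$ and $R(x,0)=0$. Put
\[Q(x,z):=m_0(x)+\ell_0(x)\coth\frac{R(x,z)}2,\qquad\bar Q(z):=\int_0^1Q(x,z)\,dx,\qquad J:=\frac{Q_z}{\bar Q'}.\]
Then the following hold on $\DD$.
\begin{itemize}
\item[(a)] $|R_z-1|+|\Im(R-z)|\le C\eps$.
\item[(b)] $|\Lambda_U'|\le C$ and $|1/\bar Q'(z)|\le C|\sinh(z/2)|^2e^{C\eps|z|}$.
\item[(c)] $J$ is holomorphic, $J(x,0)=1$, $\big|\log|J|\big|\le C\eps(1+|z|)$, and
\[|\arg J|+|J_z/J|+|J_{zz}/J|+r(z)|J_x/J|\le C\eps.\]
\item[(d)] If $|\Im\rho|<\pi+\delta/2$ and $|\Im x|<r(\rho)$, there is exactly one $z$ with $(x,z)\in\DD$ and $R(x,z)=\rho$.
\end{itemize}
\end{lem}

The proof is in section \ref{s:tech}. For real $x$ and small $z$ we have $Q(x,z)=K_{u_0(x,\cdot)}(\Lambda_U(z))$. So by \eqref{e:flux},
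\begin{equation}\label{e:pole}
Q(x,z)=\frac1{\Lambda_U(z)}+O(z),\qquad\bar Q(z)=\frac1{\Lambda_U(z)}+O(z)\qquad\text{as }z\to0.
\end{equation}
We define $\Theta(x,z):=\int_0^xJ(x',z)\,dx'$ on $\DD$. Since $J\bar Q'=Q_z$,
\begin{equation}\label{e:area}
d\Theta\wedge d\bar Q=dx\wedge dQ.
\end{equation}

\medskip\noindent\underline{Step 2:} (Solve a Riemann--Hilbert Problem)\medskip

\begin{defn}
A \emph{column} over $(t,x)\in\RE^2$ consists of an interval $I=[a,b]$, holomorphic functions $z,\theta$ on $\CC\setminus I$, and holomorphic functions $\xi,\nu$ near $I$, all real for real $q$, such that:
\begin{itemize}
\item[(C1)] $|\Im z|<\pi+\delta$, and as $q\to\infty$,
\[z\to0,\qquad\zeta:=\bar Q(z)=q+O(1/q),\qquad\theta=x-tq+O(1/q).\]
\item[(C2)] For $q\notin I$ close to $I$, and $\rho$ as in \eqref{e:rho},
\[(\xi,z)\in\DD,\qquad R(\xi,z)=\rho+\nu,\qquad\Theta(\xi,z)=\theta.\]
\end{itemize}
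\end{defn}

For a column we put
\begin{equation}\label{e:eta}
\eta:=Q(\xi,z)=m_0(\xi)+\ell_0(\xi)\frac{e^\nu(q-a)+(q-b)}{e^\nu(q-a)-(q-b)},\qquad\gamma:=(\xi,\eta).
\end{equation}
The denominator is positive on $I$. So $\eta$ is holomorphic near $I$, and $a_0(\xi)\le\eta\le b_0(\xi)$ on $I$. On $I$, the functions $\eta-a_0(\xi)$ and $\eta-b_0(\xi)$ vanish only at $a$ and $b$ respectively, and these zeros are simple.

The \emph{initial column} over $(0,x)$ is given by $I=[a_0(x),b_0(x)]$, $\xi\equiv x$, $\nu\equiv0$, $R(x,z)=\rho$ and $\theta=\Theta(x,z)$. It has $\eta=q$, and it satisfies (C1) by \eqref{e:pole} and $J(x,0)=1$.

A family of columns is called analytic if $a,b$ are real analytic in $(t,x)$, and $\xi,\nu,z,\theta+tq$ are jointly analytic in $(t,x,q)$, the last two also at $q=\infty$.

\begin{lem}[Global Solvability]\label{l:global}
The initial columns extend to an analytic family of columns over all of $\RE^2$. In every column, $z$ has no zeros in $\CC\setminus I$, so $\zeta$ is holomorphic there.
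\end{lem}

This lemma is the heart of the argument. It is proved in section \ref{s:col}.

\medskip\noindent\underline{Step 3:} (Recover the Flow)\medskip

Define $p(t,x)$ by $\zeta=q+p/q+O(q^{-2})$. By \eqref{e:area} and (C2), the two-forms $d\xi\wedge d\eta$ and $d\theta\wedge d\zeta$ in the variables $(t,x,q)$ agree for $q\notin I$ close to $I$. The first is holomorphic near $I$ and the second off $I$, so their coefficients are entire in $q$. By (C1) and Liouville's theorem,
\begin{equation}\label{e:det}
\xi_x\eta_q-\xi_q\eta_x=1,\qquad\theta_x\zeta_q-\theta_q\zeta_x=1,
\end{equation}
and likewise $\xi_t\eta_q-\xi_q\eta_t=-q$ and $\xi_t\eta_x-\xi_x\eta_t=-p_x$. Expanding $\gamma_t$ in the basis $\gamma_x,\gamma_q$, we find
\[\gamma_t+q\gamma_x-p_x\gamma_q=0.\]
Every function of $\gamma$ solves the same equation. We apply this to $f:=f_0(\xi,\eta)$, and to $\eta-a_0(\xi)$ at its simple zero:
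\begin{equation}\label{e:vlasov}
f_t+qf_x-p_xf_q=0,\qquad a_t+aa_x+p_x=0.
\end{equation}
Note that $1/C\le f\le C$ on $I$.

Let $\lambda:=\Lambda_U(z)$. Near $I$ we have $\lambda=\Lambda(\xi,\rho+\nu)$, so by \eqref{e:Lambda} the function $\lambda-f\rho$ is holomorphic across $I$. The Cauchy transform of $f\mathbf 1_I$ has the same property, and both vanish at infinity. Therefore
\begin{equation}\label{e:cauchy}
\lambda(t,x,q)=\int_I\frac{f(t,x,s)}{q-s}\,ds.
\end{equation}
By \eqref{e:pole} and (C1), $\lambda=1/q+O(q^{-3})$. Thus $\int_If\,ds=1$ and $\int_Isf\,ds=0$.

For $q\in I$ put
\[Y:=\int_a^qf\,ds,\qquad V:=\int_a^qY_x\,ds.\]
Then $Y_t+qY_x-p_xY_q=V$, because by \eqref{e:vlasov} the two sides have the same derivative in $q$ and both vanish at $q=a$. Define real analytic functions $u,v$ for $0\le y\le1$ by
\[Y(t,x,u)=y,\qquad v=V(t,x,u).\]
Differentiating gives $Y_t=-fu_t$, $Y_x=-fu_x$ and $fu_y=1$, and \eqref{e:HE} follows. Next, $\int_0^1u\,dy=\int_Isf\,ds=0$. As $v=0$ at $y=0$, this gives $v=0$ at $y=1$. At $t=0$ we have $f=f_0$ and $u=u_0$.

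For any solution of \eqref{e:HE}--\eqref{e:flux},
\begin{equation}\label{e:px}
v=-\int_0^yu_x\,dy',\qquad p_x=-\partial_x\int_0^1u^2\,dy=-2\int_0^1vu_y\,dy.
\end{equation}
So $u_0$ determines all time derivatives of $u$ at $t=0$, and the analytic solution is unique. This proves (i).

\medskip\noindent\underline{Step 4:} (Decay Estimate)\medskip

Let $u_0$ be periodic. By uniqueness, so is $u$. The symmetry $u(t,x,y)\mapsto u(-t,-x,y)$ preserves the hypotheses and the right side of \eqref{e:limit}, so it suffices to consider large positive $t$. We write $A\lesssim B$ if $A\le C_0t^{C\eps}B$ uniformly in $x$. In particular $\log t\lesssim1$.

\begin{lem}[Decay]\label{l:decay}
We have $|f_x|\lesssim1$ on $I$. There is $\mu=\mu(t)$ with $1/t\le\mu\lesssim1/t$ such that
\[|\lambda_x(t,x,s+ih)|\lesssim\frac1{t^2h^2(1+h)}\qquad\text{for }s\in\RE,\ h\ge\mu.\]
Moreover, $\zeta(t,x,q)\to q$ as $t\to\infty$ if $\Im q>0$, and $|z|\le C/|q|$ if $|q|\ge C$.
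\end{lem}

We prove this in section \ref{s:decay}, and now deduce (ii) and (iii).

Extend $V$ by zero outside $I$. It is Lipschitz in $q$, and $V_{qq}=\partial_x(f\mathbf 1_I)$ as distributions. By \eqref{e:cauchy}, its Cauchy transform $\mathcal CV$ satisfies $(\mathcal CV)_{qq}=\lambda_x$. Hence
\[|\mathcal CV(s+i\mu)|\le\int_\mu^\infty h\,|\lambda_x(s+ih)|\,dh\lesssim t^{-2}.\]
Let $M_0:=\sup_I|V|$ and $M_1:=\sup_I|V_q|$. The Poisson integral $-\pi^{-1}\Im\mathcal CV(s+i\mu)$ differs from $V(s)$ by at most $CM_1\mu\log(1/\mu)$. So for some $A$ with $1\le A\lesssim1$,
\[M_0\le A(t^{-2}+M_1/t).\]
On the other hand, Taylor's formula on $I$ gives $M_1\le2M_0/l+l\sup_I|f_x|$ for $0<l\le|I|/2$. Taking $l=4A/t$, we obtain $M_1\lesssim t^{-1}$, and then $M_0\lesssim t^{-2}$. Since $v=V$, $u_x=-V_q/f$ and $u_y=1/f$, this and \eqref{e:px} give
\[|u_x|\lesssim t^{-1},\qquad|v|+|p_x|\lesssim t^{-2}.\]
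By \eqref{e:px} the pressure is periodic, so $|\av u_t|=|\av{vu_y}|\lesssim t^{-2}$. Thus $\av u$ converges to an increasing function $U_\infty$, and $|u-U_\infty|\lesssim t^{-1}$.

Finally, let $\bar K$ be the right side of \eqref{e:limit}. For $q$ in a neighborhood of infinity that does not depend on $t$,
\[\zeta=\bar Q(z)=\bar K(\lambda)=\bar K\big(G_{u(t,x,\cdot)}(q)\big).\]
Letting $t\to\infty$ with $\Im q>0$ yields $q=\bar K(G_{U_\infty}(q))$, which is \eqref{e:limit}.
\end{proof}

\section{Basic Properties and Continuation of Columns}\label{s:col}

In this section we prove lemma \ref{l:global}. We first derive bounds valid for every column, and then show that columns can be deformed.

Write $d=d(q):=\operatorname{dist}(q,I)$. If $F$ is holomorphic on $\widehat\CC\setminus I$, with $F(\infty)=0$ and $|\Im F|\le M$, then
\begin{equation}\label{e:schwarz}
|F'|\le CM/d,\qquad|F|\le CM\log(1+|I|/d).
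\end{equation}
The first bound is the interior gradient estimate for $\Im F$. The second follows from the Borel--Carath\'eodory inequality at infinity when $d\ge|I|$, and then for all $d$ by integrating the first.

\begin{prop}\label{p:basic}
Every column satisfies $|a-U(0)|+|b-U(1)|\le C\eps$. On $\CC\setminus I$ we have $|\Im(z-\rho)|\le C\eps$, $z\ne0$ and $|z_q|\le C/d$. If $d\ge1$, then $|z|\le C/d$ and $|1/\bar Q'(z)|\le C/d^2$. If $d\le1$, then for all $c\in\RE$,
\begin{gather}
1/C\le|z|\le C\log(e/d),\qquad|J(c,z)|^{\pm1}\le Cd^{-C\eps},\label{e:Jd}\\
|1/\bar Q'(z)|\le Cd^{-C\eps}\big(|q-a|^{-1}+|q-b|^{-1}\big).\label{e:Qd}
\end{gather}
\end{prop}

\begin{proof}
Near $I$ we have $z-\rho=z-R(\xi,z)+\nu$, and $\Im\nu\to0$ as $d\to0$. By lemma \ref{l:data}(a) and the maximum principle, $|\Im(z-\rho)|\le C\eps$ everywhere. So \eqref{e:schwarz} applies to $z-\rho$.

Regard $z$ as a function of $\rho$. Then $|z'-1|+|z''|\le C\eps$ for $|\Im\rho|\le1$, while $|\Im z|\ge\frac12$ for $|\Im\rho|\ge1$. Hence $|z|\ge\frac12\min(1,|\rho|)$. By \eqref{e:pole} and its analogue for $U$, we have $\bar Q(z)=2\ell_U/z+m_U+O(z)$. By (C1) this equals $2\ell/\rho+m+O(\rho)$. Comparing coefficients gives $|\ell-\ell_U|+|m-m_U|\le C\eps$.

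The remaining bounds follow from \eqref{e:schwarz} and lemma \ref{l:data}(b),(c), since $e^{|\Re\rho|}\le C(|q-a|^{-1}+|q-b|^{-1})$ for $d\le1$.
\end{proof}

For $c\in\RE$ we define on $\CC\setminus I$ the holomorphic function
\[\Phi_c(q):=\theta(q)-\Theta(c,z(q))=x-c-tq+O(1/q).\]

\begin{prop}[Counting Zeros]\label{p:twist}
Let $t\ne0$. Then $\xi_q\ne0$ on $I$, and $(\theta_q,z_q)\ne0$ on $\CC\setminus I$. If $s\in I$ and $c=\xi(s)$, then
\begin{equation}\label{e:factor}
\Phi_c(q)=-t(q-s)e^{L_s(q)},\qquad L_s(\infty)=0,\qquad|\Im L_s|\le C\eps,
\end{equation}
with $L_s$ holomorphic on $\widehat\CC\setminus I$. Moreover $|\xi(s)-x+ts|\le C\eps|t|$.
\end{prop}

\begin{proof}
Let $c\in\RE$. By (C2) and lemma \ref{l:data}(c), near $I$ we have
\begin{equation}\label{e:cone}
\Phi_c=(\xi-c)J_c,\qquad J_c:=\int_0^1J(c+\tau(\xi-c),z)\,d\tau,\qquad|\arg J_c|\le C\eps.
\end{equation}
Since $\Phi_c$ has a simple pole at infinity, $\xi\not\equiv c$. We apply the argument principle on a contour that closely surrounds $I$. Counting multiplicities, it gives
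\begin{equation}\label{e:count}
\#\{\text{zeros of }\xi-c\text{ on }I\}+\#\{\text{zeros of }\Phi_c\text{ in }\CC\setminus I\}=1.
\end{equation}

Take $c=\xi(s)$. Then $s$ is the only zero of $\xi-c$ on $I$, it is simple, and $\Phi_c$ has no zeros. As $\widehat\CC\setminus I$ is simply connected, $L_s$ is well defined, and it is real on $\RE\setminus I$. Near $I$,
\[e^{L_s}=J_c\cdot\frac{\xi-c}{-t(q-s)}.\]
The last factor is holomorphic near $I$, and real and nonzero on $I$. It is positive at real points just outside $I$, hence on $I$. So $\Im L_s=\arg J_c+o(1)$ as $d\to0$, and the maximum principle gives \eqref{e:factor}. The bound on $\xi(s)$ follows by comparing constant terms at infinity and using \eqref{e:schwarz}.

Finally, fix $q_*\notin I$. The function $\Re J(\cdot,z(q_*))$ has a positive lower bound on $\RE$. So there is $c\in\RE$ for which $\Phi_c(q_*)=i\tau$ is purely imaginary. If $\tau=0$, then $\Phi_c'(q_*)\ne0$ by \eqref{e:count}. Suppose $\tau\ne0$. We have $\Im\xi=O(d)$, and $|J_c|\le Cd^{-C\eps}$ by \eqref{e:Jd} and lemma \ref{l:data}(c). So by \eqref{e:cone}, the distance from $\Phi_c$ to the double cone $\{w:|\Im w|\le|\Re w|\}$ tends to zero with $d$. Near $I$, therefore, $\Phi_c$ avoids the ray $i\tau[1,\infty)$, and $\Phi_c-i\tau$ has winding number zero around $I$. It follows that $\Phi_c-i\tau$ has exactly one zero, and again $\Phi_c'(q_*)\neq0$. In both cases $(\theta_q,z_q)\ne0$ at $q_*$.
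\end{proof}

From now on, $s(q)$ is the point of $I$ nearest to $q$, and $c(q):=\xi(s(q))$.

\begin{prop}[Uniform Analyticity]\label{p:radius}
Let $t\ne0$ and $d_0:=C_0^{-1}(1+|t|)^{-1-C\eps}$, with $C$ and $C_0$ large enough. Then $\xi,\nu,\eta$ extend holomorphically to $\{d<d_0\}$. For $0<d<d_0$, the relations in \textup{(C2)} hold, $|\eta|\le C$, and, with $c=c(q)$,
\begin{equation}\label{e:xi}
|\xi(q)-c|\le\frac{2|\Phi_c(q)|}{|J(c,z)|}\le\frac{r(z)}2.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{e:factor} and \eqref{e:schwarz}, $|\Phi_c(q)|\le C|t|d^{1-C\eps}$ for $d\le1$. Together with \eqref{e:Jd}, this gives the second inequality in \eqref{e:xi} for $d<d_0$.

On the disk $|\chi-c|<r(z)$ we have $|J(\chi,z)/J(c,z)-1|\le\frac12$ by lemma \ref{l:data}(c). So the equation $\Theta(\chi,z(q))=\theta(q)$ has exactly one solution $\chi(q)$ in this disk, and $|\chi-c|\le2|\Phi_c|/|J(c,z)|$. The center and radius of the disk are continuous in $q$. By uniqueness and the implicit function theorem, $\chi$ is holomorphic on $\{0<d<d_0\}$.

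Close to $I$ we have $|\xi(q)-c|=O(d)<r(z)$, so $\chi=\xi$ there. This extends $\xi$. The formulas $\nu=R(\xi,z)-\rho$ and $\eta=Q(\xi,z)$ extend $\nu$ and $\eta$, and $\eta$ is bounded because $|z|\ge1/C$.
\end{proof}

We say that a sequence of columns \emph{converges} if $t,x,a,b$ converge, $\xi,\nu$ converge uniformly near the limiting interval, and $z,\theta$ converge locally uniformly off it.

\begin{prop}[Compactness]\label{p:compact}
If $(t_n,x_n)\to(t,x)$ with $t\ne0$, then any sequence of columns over $(t_n,x_n)$ has a subsequence converging to a column over $(t,x)$.
\end{prop}

\begin{proof}
By proposition \ref{p:basic}, the intervals stay bounded and do not shrink to a point, and $z$ is locally uniformly bounded. Proposition \ref{p:twist} bounds $\xi$ on $I$. It therefore bounds $\theta=\Phi_c+\Theta(c,z)$, with $c=\xi(a)$, locally uniformly. Proposition \ref{p:radius} bounds $\xi$ and $\nu$ on $\{d=d_0/2\}$, hence inside this curve. Now apply Montel's theorem. The inequalities $|\Im z|\le\pi+C\eps$ and $|\Im\xi|\le r(z)/2$ persist in the limit, and so do (C1) and (C2).
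\end{proof}

\begin{prop}[Deformation]\label{p:open}
Suppose that a column over $(t_*,x_*)$ has $\gamma_q\ne0$ on $I$ and $(\theta_q,z_q)\ne0$ on $\CC\setminus I$. Then it belongs to an analytic family of columns over a neighborhood of $(t_*,x_*)$. Every sequence of columns converging to it lies eventually in this family.
\end{prop}

\begin{proof}
Mark the given column with a star. Let $\Gamma$ be a thin ellipse with foci $a_*,b_*$, so that (C2) and $\partial_q\gamma_*\ne0$ hold up to $\Gamma$ and slightly beyond. Split the H\"older space $C^{1/2}(\Gamma;\CC^2)$ as $H^+\oplus H^-$. Here functions in $H^+$ extend holomorphically inside $\Gamma$, and functions in $H^-$ extend outside and vanish at infinity. Let $P$ be the projection onto $H^+$.

For $q\in\Gamma$ and $(\xi,\eta)$ near $\gamma_*(q)$, solve $Q(\xi,z)=\eta$ for $z$ near $z_*(q)$, and set $\Psi(\xi,\eta):=(\Theta(\xi,z),\bar Q(z))$. This defines a holomorphic map $\gamma\mapsto\Psi(\gamma)$ from a neighborhood of $\gamma_*$ in $H^+$ to $C^{1/2}(\Gamma;\CC^2)$. Consider the equation
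\begin{equation}\label{e:RH}
P\Psi(\gamma)=(x-tq,\,q).
\end{equation}
By (C1), it is solved by $\gamma_*$ at $(t_*,x_*)$.

The linearization at $\gamma_*$ is the Toeplitz operator $w\mapsto P(D\Psi(\gamma_*)w)$ on $H^+$. A Toeplitz operator with a smooth invertible matrix symbol is Fredholm, and its index is minus the winding number of the determinant \cite{CG}. Here $\det D\Psi=1$ by \eqref{e:area}, so the index is zero.

Let $w^+$ be in the kernel, so that $w^-:=D\Psi(\gamma_*)w^+\in H^-$. On $\Gamma$,
\[\det(w^+,\partial_q\gamma_*)=\det\big(w^-,\partial_q(\theta_*,\zeta_*)\big).\]
The left side extends inside $\Gamma$. The right side extends outside and vanishes at infinity. So both are zero. By hypothesis $\partial_q\gamma_*\ne0$ inside, and $\partial_q(\theta_*,\zeta_*)\ne0$ outside, with limit $(-t_*,1)$. Hence $w^+=\varphi\,\partial_q\gamma_*$ and $w^-=\varphi\,\partial_q(\theta_*,\zeta_*)$ for a single entire function $\varphi$ vanishing at infinity. Thus $w^+=0$.

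By the implicit function theorem, \eqref{e:RH} has a unique solution $\gamma$ near $\gamma_*$, and it is analytic in $(t,x)$. By uniqueness it is real for real $q$, and it does not change if $\Gamma$ is replaced by a thinner ellipse.

We check that $\gamma$ comes from a column. By \eqref{e:RH}, $\Psi(\gamma)$ extends outside $\Gamma$ to a pair $(\theta,\zeta)$ with the expansions in (C1). Since $\bar Q$ is locally biholomorphic as a map into $\widehat\CC$, we can write $\zeta=\bar Q(z)$ there, with $z$ uniformly close to $z_*$. Inside $\Gamma$, Rouch\'e's theorem shows that $\eta-a_0(\xi)$ and $\eta-b_0(\xi)$ have one zero each. Call these real zeros $a$ and $b$, and define $\nu$ close to $\nu_*$ by
\[e^\nu=\frac{(\eta-a_0(\xi))(q-b)}{(\eta-b_0(\xi))(q-a)}.\]
If $\Gamma$ was chosen thin enough, and $\gamma$ is then close enough to $\gamma_*$, we have inside $\Gamma$
\[|\Im\nu|<\delta/2,\qquad|\Im\xi|\le|\Im q|^{1/2}<r(\rho+\nu)\qquad(q\notin I).\]
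The last inequality holds because $|\rho|\le C\log(e/|\Im q|)$. So lemma \ref{l:data}(d) allows us to define $z$ and $\theta$ between $I$ and $\Gamma$ by (C2). On $\Gamma$ they agree with the outer functions, hence they are holomorphic across $\Gamma$. This gives the analytic family.

Any column close to the given one yields a solution of \eqref{e:RH} close to $\gamma_*$, and it is recovered from that solution in the way just described. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of lemma \ref{l:global}]
Proposition \ref{p:open} applies to the initial columns, since they have $\gamma_q=(0,1)$ and $z_q\ne0$. By its last assertion, the local families fit together into an analytic family near the line $t=0$ that contains the initial columns.

Fix $x$, and suppose that this family has been continued analytically along $[0,T)\times\{x\}$, with $0<T<\infty$. By proposition \ref{p:compact}, its members over some sequence $(t_n,x)$ with $t_n\uparrow T$ converge to a column over $(T,x)$. By propositions \ref{p:twist} and \ref{p:open}, this column lies in a local analytic family, which contains the members over $(t_n,x)$ for large $n$. The same two propositions, applied at $(t_n,x)$, show that the two families agree near that point. So the continuation extends past $T$.

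Negative times are treated in the same way. A chain of disks covering a compact segment also covers the nearby parallel segments, so the continuations for different $x$ form one analytic family on $\RE^2$. The statement about zeros of $z$ is part of proposition \ref{p:basic}.
\end{proof}

\begin{rem}
Proposition \ref{p:twist} has a simple physical meaning. Among the particles that pass a given position at a given time $t>0$, the faster ones started strictly further to the left. In other words, two particles released from the same vertical line never meet on a vertical line again. This is obvious without pressure, and \eqref{e:count} shows that the pressure never destroys it.
\end{rem}

\section{Proof of Decay Lemma \ref{l:decay}}\label{s:decay}

Here $u_0$ has period $1$ and $t$ is large, so that $t\le1/d_0\lesssim t$. We have $\av J=1$ and $\av{|J|}\le2$. In particular $\Theta(x,z)-x$ is periodic, and lemma \ref{l:data}(c) gives
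\begin{equation}\label{e:per}
|\Im\Theta(c,z)|+|\Theta_z(c,z)|+|\Theta_{zz}(c,z)|\le C\eps\qquad\text{for }c\in\RE.
\end{equation}
As $d\to0$, we have $\Phi_{c(q)}(q)\to0$ by \eqref{e:factor}. So $|\Im(\theta-x+tq)|\le C\eps$ by the maximum principle, and by \eqref{e:schwarz},
\begin{equation}\label{e:thetaq}
|\theta_q+t|\le C\eps/d.
\end{equation}

\medskip\noindent\underline{Step 1:} (Compare $\partial_x$ with $\partial_q$)\medskip

Fix a Lipschitz function $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $c=c(q)$, put
\begin{gather*}
\chi:=c+\beta(4d/d_0)(\xi-c),\qquad W:=\beta(td)\,\Theta_z(\chi,z),\\
D:=\theta_q-Wz_q,\qquad\psi:=\frac{\theta_x-Wz_x}{D}.
\end{gather*}
We claim that
\begin{equation}\label{e:D}
|D|\ge t/2\quad\text{if }d\ge1/t,\qquad\quad|D|\ge t\,d^{C\eps}/C\quad\text{if }0<d\le1/t.
\end{equation}
If $d\ge1/t$, then $\chi=c$, and the claim follows from \eqref{e:per}, \eqref{e:thetaq} and $|z_q|\le C/d$. If $d\le1/t$, let $s=s(q)$ and differentiate \eqref{e:factor} with $s$ and $c$ held fixed. By \eqref{e:schwarz},
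\[\theta_q-\Theta_z(c,z)z_q=-te^{L_s}\big(1+(q-s)L_s'\big)=-te^{L_s}(1+O(\eps)).\]
By lemma \ref{l:data}(c) and \eqref{e:xi}, this differs from $D$ by at most
\[C\eps|\chi-c|\,|J(c,z)|/d\le C\eps|\Phi_c|/d=C\eps t|e^{L_s}|.\]
Since $|e^{L_s}|\ge d^{C\eps}/C$, the claim follows.

For $0<d<d_0/4$, the function $W=\Theta_z(\xi,z)$ is holomorphic, and so is $\psi$. Differentiating $\theta=\Theta(\xi,z)$ gives $D=J(\xi,z)\xi_q$ there, and $\psi=\xi_x/\xi_q$ close to $I$. So $\psi$ is holomorphic across $I$. For $d>2/t$, the function $\psi=\theta_x/\theta_q$ is holomorphic and tends to $-1/t$ at infinity.

Thus $\psi$ is locally Lipschitz on $\CC$, and $\bar\partial\psi$ is supported in the layer $S:=\{d_0/4\le d\le2/t\}$. By \eqref{e:det},
\[\bar\partial\psi=\frac{\theta_xz_q-\theta_qz_x}{D^2}\,\bar\partial W=\frac{\bar\partial W}{\bar Q'(z)D^2}.\]
On $\{d<d_0\}$ we have $|\Im\xi|+|\eta|\le C$. Hence
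\begin{equation}\label{e:gammaq}
|\xi_q|+|\eta_q|\le C/d_0\lesssim t\qquad\text{for }d\le d_0/2.
\end{equation}
On $S$ it follows that $|\nabla\chi|+|z_q|\lesssim t$. Also $\Theta_z$, $\Theta_{zz}$ and $\Theta_{xz}=J_z$ are $\lesssim1$ at $(\chi,z)$, by \eqref{e:Jd}, \eqref{e:xi}, \eqref{e:per} and lemma \ref{l:data}(c). So $|\nabla W|\lesssim t$, and \eqref{e:Qd} and \eqref{e:D} give
\[|\bar\partial\psi|\lesssim t^{-1}\big(|q-a|^{-1}+|q-b|^{-1}\big)\mathbf 1_S.\]
Consequently $\|\bar\partial\psi\|_{L^\infty}\lesssim1$ and $\|\bar\partial\psi\|_{L^1}\lesssim t^{-2}$. The Cauchy--Pompeiu formula $\psi+1/t=\frac1{\pi q}*\bar\partial\psi$ now yields
\begin{equation}\label{e:psi}
|\psi|\lesssim\frac1t\quad\text{on }\CC,\qquad\quad\Big|\psi+\frac1t\Big|\lesssim\frac1{t^2\Im q}\quad\text{for }\Im q\ge\frac4t.
\end{equation}

\medskip\noindent\underline{Step 2:} (Estimate on the Interval)\medskip

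The function $1/\xi_q=J(\xi,z)/D$ is holomorphic on $\{d\le d_0/4\}$. It is $\lesssim1/t$ on the boundary of this set, hence on $I$. By \eqref{e:det}, on $I$ we have
\[\xi_x=\psi\xi_q,\qquad\eta_x=\psi\eta_q-1/\xi_q.\]
So $|\gamma_x|\lesssim1$ by \eqref{e:gammaq} and \eqref{e:psi}, and therefore $|f_x|\lesssim1$.

\medskip\noindent\underline{Step 3:} (Estimate in the Upper Half-Plane)\medskip

Let $B:=\zeta-q$. It is periodic in $x$, because $u$ determines $\lambda$, and $\lambda$ determines $z$. By \eqref{e:Jd} and the maximum principle, $|B|\le C$, and so $|B|\le C/|q|$ for large $q$. Put
\[N(h):=\sup\{|B_q(t,x,q)|:x\in\RE,\ \Im q\ge h\}\le C/h.\]
For $\Im q\ge h\ge4/t$, the second identity in \eqref{e:det} reads $B_x=\psi B_q+(\psi-1/\theta_q)$. By \eqref{e:thetaq} and \eqref{e:psi},
\begin{equation}\label{e:B}
\Big|B_x+\frac{B_q}t\Big|\lesssim\frac{1+N(h)}{t^2h}.
\end{equation}
Taking the mean in $x$ gives $|\av B_q|\lesssim(1+N(h))/(th)$. Also, \eqref{e:B} gives $|B-\av B|\le\sup_x|B_x|\lesssim(1+N(h))/t$. We apply Cauchy's estimate to $B-\av B$ and add the two bounds. The result is that for some $h_0$ with $4/t\le h_0\lesssim1/t$,
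\begin{equation}\label{e:N}
N(2h)\le\frac{h_0}{2h}\,(1+N(h))\qquad\text{for all }h\ge4/t.
\end{equation}
By induction, $N(2^kh_0)\le1+2^{-k(k+1)/2}N(h_0)$, where $N(h_0)\le Ct$. Take $k=\lceil\sqrt{2\log_2t}\,\rceil$. Then $N(2^kh_0)\le C$ and $2^k\lesssim1$.

Set $\mu:=2^{k+1}h_0$. For $h=\Im q\ge\mu$, \eqref{e:N} and \eqref{e:B} give
\[|B_q|\lesssim\frac1{th},\qquad|B_x|\lesssim\frac1{t^2h}.\]
The first bound and the uniform decay of $B$ at infinity show that $B\to0$ in the upper half-plane. The second gives the estimate for $\lambda_x=\Lambda_U'(z)B_x/\bar Q'(z)$, because $|1/\bar Q'(z)|\lesssim h^{-1}(1+h)^{-1}$ by proposition \ref{p:basic}. The bound on $z$ is also contained in that proposition. \qed

\section{Proof of Technical Lemma \ref{l:data}}\label{s:tech}

The function $U$ is injective near $[0,1]$. By Rouch\'e's theorem and Cauchy's estimates, $g(x,s)$ is holomorphic for $|\Im x|<\sigma$ and $s$ in a fixed neighborhood $\mathcal O$ of $[-1,1]$, and $|g-g_U|\le C\eps$ there.

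For a bounded holomorphic function $F$ on $\mathcal O$, let $\Lambda[F]$ be given by \eqref{e:Lambda} with $F$ in place of $g$. For small $\delta$, it is holomorphic on $|\Im\rho|<\pi+4\delta$. Since $\coth(\rho/2)=\pm1+O(e^{-|\rho|})$ as $\Re\rho\to\pm\infty$,
\begin{equation}\label{e:LF}
|\Lambda[F]'(\rho)-F(\pm1)|+|\Lambda[F]''(\rho)|\le Ce^{-|\rho|/2}\sup|F|\qquad\text{for }\pm\Re\rho\ge0.
\end{equation}
In particular $|\Lambda_U'|\le C$ and $|\Lambda_\rho-\Lambda_U'|\le C\eps$. Condition \eqref{e:stable} says exactly that $|\Lambda_U'|\ge1/C$ for $|\Im\rho|<\pi$. After decreasing $\delta$, both $|\Lambda_U'|$ and $|\Lambda_\rho|$ are at least $1/C$ for $|\Im\rho|<\pi+4\delta$.

We construct $R$ on the larger set
\[\DD':=\{(x,z):|\Im z|<\pi+2\delta,\ (1+|z|)|\Im x|<\sigma\}\]
by solving $R_z=\Lambda_U'(z)/\Lambda_\rho(x,R)$, $R(x,0)=0$, along rays from $z=0$. As long as $|\Im R|\le\pi+3\delta$ and $|R-z|\le|z|/2$, \eqref{e:LF} gives
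\[|R_z-1|\le C\eps+Ce^{-|z|/4}|R-z|.\]
By Gr\"onwall's inequality, $|R-z|\le C\eps|z|$ and $|R_z-1|\le C\eps$.

Next let $k_\pm(x):=g_U(\pm1)/g(x,\pm1)$. The function $g_U-k_\pm g(x,\cdot)$ is $O(\eps)$ and vanishes at $\pm1$. Applying \eqref{e:LF} to it, we get for $\pm\Re z\ge0$
\[|R_z-k_\pm|\le C\eps(1+|z|)e^{-|z|/4},\qquad\text{hence}\qquad R=k_\pm z+O(\eps).\]
Now $k_\pm=1+O(\eps)$ for $|\Im x|<\sigma$, and $k_\pm$ is real for real $x$. So $|\Im k_\pm|\le C\eps|\Im x|/\sigma$, which gives $|\Im(R-z)|\le C\eps$ on $\DD'$. This improves both of our provisional assumptions. Thus $R$ exists and is holomorphic on $\DD'$, and (a) holds.

Let $Q_U:=m_U+\ell_U\coth(z/2)$. For $\pm\Re z\ge0$,
\[\frac{Q_z}{Q_U'}=\frac{\ell_0}{\ell_U}\,R_z\,e^{\mp(R-z)}\Big(\frac{1-e^{\mp z}}{1-e^{\mp R}}\Big)^2=e^{\mp(R-z)}(1+O(\eps)).\]
This quotient has argument $O(\eps)$, and the logarithm of its modulus is $O(\eps(1+|z|))$. The same is then true of its mean $\bar Q'/Q_U'$ over $0\le x\le1$, and of $J$. This proves (b), and the bounds on $\log|J|$ and $\arg J$ in $\DD'$.

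Around each point of $\DD$, the set $\DD'$ contains the polydisk with radii $r(z)$ and $\delta$. Interior estimates for $\arg J=\Im\log J$ therefore give the derivative bounds in (c). The identity $J(x,0)=1$ follows from \eqref{e:pole}.

For (d), the map $z\mapsto\rho+z-R(x,z)$ is, by (a), a contraction of the set $\{|\Im z|\le\pi+\frac34\delta,\ |z|\le\frac32|\rho|\}$ into itself, and $(x,z)\in\DD$ on this set. Uniqueness holds because $\Re R_z>0$ and the slices $\{z:(x,z)\in\DD\}$ are convex. \qed

\section{Smallness in \texorpdfstring{$C^\infty$}{C-infinity} Is Not Enough}\label{s:sharp}

Formula \eqref{e:limit} is also an obstruction, since its right side need not be of the form $K_\phi$.

\begin{prop}\label{p:sharp}
There are smooth periodic data $u_0$ satisfying \eqref{e:flux}, arbitrarily close to $y-\frac12$ in $C^\infty$, for which no periodic $C^1$ solution of \eqref{e:HE}--\eqref{e:flux} exists for all $t\ge0$ and converges uniformly to a shear flow.
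\end{prop}

\begin{proof}
Suppose that $u$ is such a solution, with limit $U_\infty$. Integrating the equation for $1/(q-u)$ in $y$ shows that $G=G_{u(t,x,\cdot)}$ satisfies $G_t+qG_x-p_xG_q=0$. Its inverse therefore satisfies $K_t+KK_x+p_x=0$, so $\av K$ is conserved; these are the conservation laws of \cite{Ben}. The coefficients of $K$ are polynomials in the moments of $u$. Hence \eqref{e:limit} must hold.

Take a nonconstant smooth periodic function $\kappa$, close to $1$ in $C^\infty$, with $\max\kappa=1$. Then $\av{\frac\kappa2\cot\frac{\kappa\alpha}2}$ is positive for $0<\alpha\le\pi$, and so for $0<\alpha\le\alpha_1$ with some $\alpha_1\in(\pi,2\pi)$. Let $\chi\ge0$ be smooth, periodic, not identically zero, and supported in $\{\kappa\alpha_1>\pi\}$. For small $\tau>0$, put
\[K(x,\lambda):=\frac\kappa2\coth\frac{\kappa\lambda}2-\tau\chi(x)\frac{\lambda e^{-\lambda^2}}{\lambda^2+\alpha_1^2}.\]
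Where $\chi=0$, this is $K_\phi$ for the profile $\phi=\kappa(x)(y-\frac12)$.

Near the support of $\chi$, on a strip slightly wider than $|\Im\lambda|\le\pi/\kappa$, we can write $K=\frac\kappa2\coth\frac\rho2$ with $\rho=\kappa\lambda+O(\tau e^{-|\lambda|^2/2})$. Inverting, we get $\lambda=\rho/\kappa+E(x,\rho)$ for $|\Im\rho|\le\pi$, where $E$ and each of its derivatives are $O(\tau e^{-|\rho|^2/4})$. As a function of $q=\frac\kappa2\coth\frac\rho2$, this $\lambda$ is holomorphic off $[-\frac\kappa2,\frac\kappa2]$, grows logarithmically at the endpoints, and equals $1/q+O(q^{-3})$ at infinity. So it is the Cauchy transform of its jump density, which has mass one and mean zero. By the Gaussian decay of $E$, this density is smooth up to the endpoints and tends to $1/\kappa$ in $C^\infty$ as $\tau\to0$. Thus $K(x,\cdot)=K_{u_0(x,\cdot)}$ for a smooth datum $u_0$ that is close to $\kappa(x)(y-\frac12)$.

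For $0<\alpha<\alpha_1$,
\[i\av{K(x,i\alpha)}=\Big\langle\frac\kappa2\cot\frac{\kappa\alpha}2\Big\rangle+\tau\av\chi\frac{\alpha e^{\alpha^2}}{\alpha_1^2-\alpha^2}>0.\]
So $\av{K(x,i\alpha)}$ is not real, and \eqref{e:limit} implies, by analytic continuation, that $G_{U_\infty}(\av{K(x,i\alpha)})=i\alpha$ on all of $(0,\alpha_1)$. But the displayed function tends to $+\infty$ at both ends of this interval, so it is not injective. This is a contradiction.
\end{proof}

Proposition \ref{p:sharp} does not decide whether it is global existence or convergence that fails for these data.

\end{document}
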